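\documentclass{amsart}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{Factorization of birational extensions implies resolution of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $R$ be a regular local ring with quotient field $K$, and let $V$ be a valuation ring of $K$ which dominates $R$. Choose a nonzero prime $P$ such that $R/P$ is regular, and an element $f\in P$ of least value. The localization of $R[\frac{P}{f}]$ at the center of $V$ is a regular local ring, the monoidal transform of $R$ along $V$ with center $P$.

A birational extension $R\rightarrow S$ is an inclusion of regular local rings with the same quotient field, in which $S$ dominates $R$. If $V$ dominates $S$, a local factorization along $V$ is a diagram
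$$
\begin{array}{lllll}
&&T&&\\
&\nearrow&&\nwarrow&\\
R&&\rightarrow&&S
\end{array}
$$
in which $T$ is reached from each of $R$ and $S$ by finitely many monoidal transforms along $V$. Abhyankar's local factorization conjecture (page 237 of \cite{Ab2}, in the form stated in \cite{CS}) asserts that such a diagram always exists when $R$ and $S$ have dimension $n\ge 3$.

In dimension two one may take $T=S$, by the theorem of Zariski and Abhyankar \cite{Ab1}. This fails in higher dimension \cite{Sa}, \cite{Sh}. For algebraic local rings of characteristic zero, the conjecture was proved in dimension three by Cutkosky \cite{C1}, after work of Christensen \cite{Ch}. In all dimensions it follows from local monomialization \cite{C2} and a theorem on monomial extensions due to Karu \cite{K}, of which Cutkosky and Srinivasan \cite{CS} gave a proof by linear algebra. Karu states the result for excellent regular local rings containing a field of characteristic zero. Local monomialization is false in positive characteristic \cite{C5}.

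There are two global forms of the problem. Weak factorization connects birational smooth projective varieties by blowups and blowdowns with smooth centers. It holds in characteristic zero \cite{AKMW}, \cite{W}, and it would follow in positive characteristic from functorial resolution and principalization \cite{AT}. Strong factorization requires all of the blowups to come first. Tschinkel and Zhang \cite{TZ} recently proved it for threefolds in characteristic zero, by proving Oda's toric conjecture in dimension three and applying toroidalization \cite{C3}.

In dimension at least three, the general theorems above all use resolution of singularities or local uniformization. Their statements mention only regular rings and smooth varieties, so one might hope to prove them without resolution. We show in this paper that each of the three statements implies the corresponding form of resolution.

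Over any field, the local factorization conjecture in dimensions $\le n+2$ implies local uniformization in dimension $n$ (Theorem \ref{TheoremLU}). More generally, if it holds for the rings essentially of finite type over a regular local ring $A$, then local uniformization holds over $A$, and $A$ is excellent (Theorem \ref{TheoremExc}).

It follows that the conjecture, as stated, is false. In Section 4 we give explicit counterexamples in every dimension $n\ge3$, containing any given field. In dimension three, $R$ and $S$ cannot be joined by any chain of monoidal transforms and their inverses through three dimensional rings. In dimension $n\ge 4$, two monoidal transforms of a single ring need not have a common iterated monoidal transform.

In Section 5 we show that, over an algebraically closed field, weak factorization in dimension $n+2$, in the form proved in \cite{AKMW}, implies resolution with simple normal crossings in dimension $n$ (Theorem \ref{TheoremRes}). Strong factorization implies resolution and principalization (Corollary \ref{CorStrong}). Only birational maps of ${\bf P}^1$-bundles are needed for resolution. For these maps we prove a converse (Theorem \ref{TheoremBundle}), which gives strong factorization for all triangular birational maps of $({\bf P}^1)^n$, in characteristic zero for all $n$ and in positive characteristic for $n\le 4$.

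We do not settle the local conjecture for excellent rings of positive or mixed characteristic, nor Oda's conjecture in dimension $\ge4$. Our results show that the first problem, in dimensions up to six, contains local uniformization of fourfolds, one dimension beyond the theorem of Cossart and Piltant \cite{CP}.

To our knowledge these implications have not been recorded before, though several ingredients are known. The passage from resolution to excellence is Grothendieck's (7.9.5 of \cite{G}), and we adapt it to valuations. The reduction of uniformization to hypersurfaces goes back to Zariski \cite{Z}. The ring in Section 4 is Nagata's. Lin and Shinder \cite{LS} followed exceptional divisors through a factorization in order to identify its centers.

The idea is as follows. If $B$ is regular and $f\in B$, then $B[z]$ and $B[\frac{z}{f}]$ are both regular, however singular $B/(f)$ may be. At the generic point of $z=f=0$, the second ring is a quadratic transform of the first. Some center of any factorization must therefore be birational to $B/(f)$, and centers are regular.

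\section{Centers of monoidal transforms}

The center of a valuation ring $W$ on a subring $T$ is the prime $m_W\cap T$. Suppose that $W$ is a valuation ring of $K$ with residue field $L$, and that $O$ is a valuation ring of $L$. We write $W\circ O$ for the composite valuation ring, the preimage of $O$ in $W$. If $V=W\circ O$ dominates a local ring $T$, and $Q$ is the center of $W$ on $T$, then $W$ dominates $T_Q$ and $O$ dominates $T/Q$.

\begin{Definition}
Suppose that $D$ is a Noetherian local domain, and that $O$ is a valuation ring of its quotient field which dominates $D$. We say that $D$ is {\bf uniformizable} along $O$ if there is a regular local ring $D'$ with $D\subset D'\subset O$, which is essentially of finite type over $D$ and is dominated by $O$.
\end{Definition}

\begin{Lemma}\label{LemmaStep}
Suppose that $V=W\circ O$, and that $T'$ is the monoidal transform of $T$ along $V$ with center $P$. Let $Q$ and $Q'$ be the centers of $W$ on $T$ and $T'$.
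\begin{enumerate}
\item $T'/Q'$ is essentially of finite type over $T/Q$.
\item If $Q$ has height two and $T'_{Q'}\ne T_Q$, then $P=Q$. In this case $T/Q$ is regular, and $T'_{Q'}$ is the quadratic transform of $T_Q$ along $W$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first statement holds because $T'$ is essentially of finite type over $T$.

Let $f\in P$ have least value for $V$. Since $V\subset W$, it also has least value for $W$, and $T'_{Q'}$ is the localization of $T_Q[\frac{P}{f}]$ at the center of $W$. If $P\not\subset Q$, then $f\notin Q$, so that $T'_{Q'}=T_Q$. If $P$ has height one, then $P=fT$ and $T'=T$. Under the assumptions of (2), $P$ is therefore a prime of height at least two contained in $Q$. Thus $P=Q$, and the remaining assertions follow.
\end{proof}

\begin{Lemma}\label{LemmaCenter}
Suppose that $V=W\circ O$, and that
$$
T_0\rightarrow T_1\rightarrow\cdots\rightarrow T_t
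$$
is a sequence of monoidal transforms along $V$. Let $Q_i$ be the center of $W$ on $T_i$. Suppose that $Q_0$ has height two, that the quotient field of $T_0/Q_0$ is the residue field of $W$, and that $T_t\not\subset (T_0)_{Q_0}$. Then $T_0/Q_0$ is uniformizable along $O$.
\end{Lemma}

\begin{proof}
Let $i$ be the least index with $(T_{i+1})_{Q_{i+1}}\ne (T_0)_{Q_0}$. Then $(T_i)_{Q_i}=(T_0)_{Q_0}$, so $Q_i$ has height two. By Lemma \ref{LemmaStep}, $T_i/Q_i$ is regular and essentially of finite type over $T_0/Q_0$. It is dominated by $O$.
\end{proof}

Now suppose that $B$ is a regular local ring and that $f\in B$ is a prime element. Let $L$ be the quotient field of $D=B/(f)$, and let $O$ be a valuation ring of $L$ which dominates $D$. With $z$ an indeterminate, set
\begin{equation}\label{eqRS}
R=B[z]_{(m_B,z)},\qquad S=B[{\textstyle\frac{z}{f}}]_{(m_B,\frac{z}{f})}.
\end{equation}
Both rings are localizations of polynomial rings in one variable over $B$. Thus $R\rightarrow S$ is a birational extension of regular local rings of dimension $\dim B+1$.

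The residue field of the discrete valuation ring $B[z]_{(z)}$ is the quotient field of $B$, so we can define
\begin{equation}\label{eqV}
W=B[z]_{(z)}\circ B_{(f)},\qquad V=W\circ O.
\end{equation}
The valuation ring $W$ has rank two and residue field $L$. Its residue map sends $\frac{z}{f}$ to $0$ and sends $B$ onto $D$. Hence $V$ dominates $S$.

\begin{Theorem}\label{TheoremHyp}
Let $R$, $S$ and $V$ be as in (\ref{eqRS}) and (\ref{eqV}). Suppose that some ring obtained from $R$ by a sequence of monoidal transforms along $V$ contains $S$. Then $B/(f)$ is uniformizable along $O$. In particular, this is so if $R\rightarrow S$ has a local factorization along $V$.
\end{Theorem}

\begin{proof}
The center of $W$ on $R$ is $Q=(z,f)$, and $R/Q=D$. The elements $z,f$ are regular parameters of the two dimensional ring $R_Q$, so $\frac{z}{f}\notin R_Q$. Since $\frac{z}{f}\in S$, Lemma \ref{LemmaCenter} applies.
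\end{proof}

\begin{Remark}
Embedded uniformization of $f$ suffices to factor (\ref{eqRS}). Suppose that monoidal transforms of $B$ along the restriction of $V$ lead to a ring $B'$ in which $f=f_1\cdots f_s$, with each $B'/(f_j)$ regular. Extending their centers to $R$ and $S$, we reach the localizations $R'$ of $B'[z]$ and $S'$ of $B'[\frac zf]$ at the center of $V$. Then $S'$ is obtained from $R'$ by the monoidal transforms with centers $(\frac{z}{f_1\cdots f_{j-1}},f_j)$, for $1\le j\le s$.
\end{Remark}

\section{Local uniformization and excellence}

\begin{Theorem}\label{TheoremLU}
Suppose that $k$ is a field, and that the local factorization conjecture holds for regular local rings of dimension $\le n+2$ which are essentially of finite type over $k$. Let $D$ be a local domain essentially of finite type over $k$, whose quotient field $L$ has transcendence degree $n$. Then $D$ is uniformizable along every valuation ring $O$ of $L$ which dominates it.
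\end{Theorem}

\begin{proof}
Write $D$ as a localization of $k[t_1,\ldots,t_N]$, where $t_1,\ldots,t_n$ is a transcendence basis of $L$. Set $L_j=k(t_1,\ldots,t_j)$. For $n\le j\le N$ we construct a regular local ring $D_j$ with quotient field $L_j$, which is essentially of finite type over $k$, contains $t_1,\ldots,t_j$, and is dominated by $O$. Let $D_n$ be the localization of $k[t_1,\ldots,t_n]$ at the center of $O$.

Suppose that $D_j$ has been constructed. The localization of $D_j[t_{j+1}]$ at the center of $O$ has the form $B/P$, where $B$ is a localization of the polynomial ring $D_j[X]$. Thus $B$ is a regular local ring of dimension $\le n+1$. Since $t_{j+1}$ is algebraic over $L_j$, the prime $P$ is nonzero. It meets $D_j$ in zero, so it has height one, and is principal.

If $\dim B=1$, then $B/P$ is a field, and we take it for $D_{j+1}$. Otherwise the rings (\ref{eqRS}) have dimension between $3$ and $n+2$. By Theorem \ref{TheoremHyp}, $B/P$ is uniformizable along $O\cap L_{j+1}$, and this gives $D_{j+1}$.

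The ring $D_N$ contains $D$, and is the required uniformization.
\end{proof}

The next lemma is the form of Grothendieck's argument which applies to a single valuation.

\begin{Lemma}\label{LemmaFormal}
Suppose that $D$ is a Noetherian local domain with quotient field $L$, and that $p$ is a prime of the completion $\hat D$ with $p\cap D=0$. Let $O^*$ be a valuation ring of the quotient field of $\hat D/p$ which dominates $\hat D/p$. If $D$ is uniformizable along $O=O^*\cap L$, then $\hat D_p$ is regular.
\end{Lemma}

\begin{proof}
By assumption there is a finitely generated $D$-subalgebra $C$ of $O$ such that $C_q$ is regular, where $q$ is the center of $O$ on $C$. Let $C^*=C\otimes_D\hat D$, a Noetherian ring. The maps from $C$ and $\hat D$ to $O^*$ induce a homomorphism $\psi:C^*\rightarrow O^*$. Let $p^*$ be its kernel, and let $q^*=\psi^{-1}(m_{O^*})$. Then $p^*\subset q^*$.

We have $C^*/m_D^jC^*=C/m_D^jC$ for all $j$. The prime $q^*$ contains $m_D$ and contracts to $q$. Hence $C_q$ and $C^*_{q^*}$ have the same completion. Thus $C^*_{q^*}$ is regular, and so is its localization $C^*_{p^*}$.

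Choose $0\ne d\in D$ with $C[\frac1d]=D[\frac1d]$. Then $C^*[\frac1d]=\hat D[\frac1d]$. Since $d\notin p^*$, and $p^*$ contracts to $p$, we have $C^*_{p^*}=\hat D_p$.
\end{proof}

\begin{Theorem}\label{TheoremExc}
Suppose that $A$ is a regular local ring, and that the local factorization conjecture holds for regular local rings essentially of finite type over $A$. Then:
\begin{enumerate}
\item Every local domain $D$ essentially of finite type over $A$ is uniformizable along every valuation ring $O$ of its quotient field $L$ which dominates it.
\item $A$ is excellent.
\end{enumerate}
\end{Theorem}

\begin{proof}
Write $D=B/P$, where $B$ is a regular local ring essentially of finite type over $A$. We prove (1) by induction on the height $c$ of $P$. There is nothing to prove if $c=0$ or if $\dim B\le1$.

Otherwise choose an element of $P$ which is not in $P^2B_P$. As $B$ is factorial, this element has a prime factor $f\in P$, and $f\notin P^2B_P$. Thus $B_P/(f)$ is a regular local ring of dimension $c-1$ with residue field $L$. Composing the order valuations of the successive members of a regular system of parameters, we obtain a valuation ring $W_1$ of its quotient field which dominates it and has residue field $L$.

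The valuation ring $W_1\circ O$ dominates $B/(f)$. By Theorem \ref{TheoremHyp}, there is a uniformization $B_1$ of $B/(f)$ along $W_1\circ O$. Let $P_1$ be the center of $W_1$ on $B_1$. The ring $(B_1)_{P_1}$ dominates $B_P/(f)$, and is birational and essentially of finite type over it. By the dimension inequality (Theorem 15.5 of \cite{M}), $P_1$ has height $\le c-1$. Further, $D\subset B_1/P_1\subset O$, and $B_1/P_1$ is essentially of finite type over $D$ and dominated by $O$. By induction $B_1/P_1$ is uniformizable along $O$, and hence so is $D$.

We now prove (2). By (1) and Lemma \ref{LemmaFormal}, $\hat D\otimes_DL$ is regular for every $D$ as in (1). Let $q$ be a prime of $A$, and let $L$ be a finite extension of the quotient field of $A/q$. Choose a finite $A/q$-subalgebra $C$ of $L$ with quotient field $L$. Then
$$
\hat A\otimes_AL=\prod_{m}\widehat{C_m}\otimes_{C_m}L,
$$
where $m$ runs over the maximal ideals of $C$, and this ring is regular. Thus the formal fibers of $A$ are geometrically regular. A regular ring is universally catenary, so $A$ is excellent (7.8.3 of \cite{G}).
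\end{proof}

Thus the hypothesis of excellence in Theorem 0.1 of \cite{K} cannot be weakened in any class of regular local rings which is stable under extensions essentially of finite type. For instance, Rotthaus \cite{R} constructed a regular local Nagata ring which is not excellent. Algebras essentially of finite type over a Nagata ring are Nagata, so the conjecture fails for Nagata (pseudogeometric) rings.

\section{Counterexamples to local factorization}

Let $k$ be any field, and choose $\tau\in xk[[x]]$ transcendental over $k(x)$. Set
$$
E=k[y]_{(y)}[[x]],\qquad g=(y+\tau)^2,\qquad F=k(x,y,g),\qquad B=F\cap E.
$$
This is the construction of Example 7 in the appendix of \cite{N}. Its regularity is a case of a theorem of Valabrega \cite{V}. We include a proof, which is valid in all characteristics.

\begin{Lemma}\label{LemmaRing}
$B$ is a two dimensional regular local ring with completion $k[[x,y]]$, and $g$ is a prime element of $B$.
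\end{Lemma}

\begin{proof}
The ring $B$ is local, and $bE\cap B=bB$ for every $b\in B$. Since $B$ contains $k[y]_{(y)}[x]$, we have $B/x^jB=E/x^jE$ for all $j$. In particular $B/xB=k[y]_{(y)}$. Thus $m_B=(x,y)$, and the primes containing $x$ are finitely generated.

Let $q$ be a nonzero prime with $x\notin q$. Dividing by powers of $x$, we see that $q$ has nonzero image in $k[y]_{(y)}$. Choose $b\in q$ whose image generates this ideal. Each $c\in q$ can be written as $c=a_0b+xc_1$ with $a_0,c_1\in B$, and then $c_1\in q$. Repeating this, and using that $E$ is $x$-adically complete, we obtain $c\in bE\cap B=bB$. Hence $q=bB$.

By Cohen's theorem $B$ is Noetherian. Its completion is that of $E$, which is $k[[x,y]]$, so $B$ is regular of dimension two.

Let $\omega$ be the order of vanishing along the prime element $y+\tau$ of $E$. As $\tau$ is transcendental over $k(x)$, $\omega$ is zero on the nonzero elements of $k[x,y]$. Since $\omega(g)=2$, it takes only even values on $k[x,y,g]$, and hence on $F$. If $b\in B$ and $\omega(b)>0$, it follows that $\frac bg\in F\cap E=B$. Thus $gB=(y+\tau)E\cap B$ is prime.
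\end{proof}

For $r\ge0$, set
$$
B_r=B[u_1,\ldots,u_r]_{(x,y,u_1,\ldots,u_r)},\qquad D_r=B_r/(g),
$$
and let $L_r$ be the quotient field of the domain $D_r$. We have
$$
\hat D_r=k[[x,y,u_1,\ldots,u_r]]/((y+\tau)^2).
$$
The nilradical $p=(y+\tau)$ is prime, it meets $D_r$ in zero, and $(\hat D_r)_p$ is not reduced. Choose a valuation ring of the quotient field of $\hat D_r/p=k[[x,u_1,\ldots,u_r]]$ which dominates this ring, and let $O_r$ be its intersection with $L_r$. By Lemma \ref{LemmaFormal},
\begin{equation}\label{eqBad}
D_r\mbox{ is not uniformizable along }O_r.
\end{equation}
When $r=0$, the ring $O_0=k[[x]]\cap L_0$ is a discrete valuation ring. By (\ref{eqBad}), it is not essentially of finite type over $D_0$.

\begin{Theorem}\label{TheoremFalse}
For every field $k$ and every $n\ge3$, there is a birational extension $R\rightarrow S$ of $n$-dimensional regular local rings containing $k$, with $S$ essentially of finite type over $R$, and a valuation ring $V$ dominating $S$, such that $R\rightarrow S$ has no local factorization along $V$.
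\end{Theorem}

\begin{proof}
Form (\ref{eqRS}) and (\ref{eqV}) from $B_{n-3}$, $g$ and $O_{n-3}$. The conclusion follows from Theorem \ref{TheoremHyp} and (\ref{eqBad}).
\end{proof}

In dimension three, the weak form of the conjecture fails as well.

\begin{Theorem}\label{TheoremWeak}
Let $R$, $S$ and $V$ be as in the proof of Theorem \ref{TheoremFalse}, with $n=3$. There is no chain
$$
R=T_0,\ T_1,\ \ldots,\ T_t=S
$$
of three dimensional regular local rings dominated by $V$ in which, for each $j$, one of $T_j$, $T_{j+1}$ is a monoidal transform of the other along $V$.
\end{Theorem}

\begin{proof}
Suppose that such a chain exists. Write $V=W\circ O$ as in (\ref{eqV}), with $O=O_0$ and $L=L_0$. Let $Q_j$ be the center of $W$ on $T_j$, and set
$$
A_j=(T_j)_{Q_j},\qquad C_j=T_j/Q_j\subset O.
$$
By Lemma \ref{LemmaStep}, one of $C_j$, $C_{j+1}$ is essentially of finite type over the other. Hence $O$ is essentially of finite type over $C_j$ if and only if it is so over $C_{j+1}$. Since $C_0=D_0$, we conclude that
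\begin{equation}\label{eqNot}
O\mbox{ is not essentially of finite type over any }C_j.
\end{equation}

We show by induction that $\dim A_j=2$, and that $L$ is finite over the quotient field of $C_j$. This is true for $j=0$. Suppose that it is true for $j$, so that $\dim C_j=1$. As $W$ has rank two and dominates $A_{j+1}$, we have $\dim A_{j+1}\ge2$.

If $\dim A_{j+1}=3$, then $C_{j+1}$ is a field. It cannot contain $C_j$, whose maximal ideal consists of nonunits of $O$. Thus $C_j$ is essentially of finite type over the field $C_{j+1}$. The integral closure of $C_j$ in $L$ is then a Dedekind domain finite over $C_j$, and $O$ is one of its localizations. This contradicts (\ref{eqNot}).

Hence $\dim A_{j+1}=2$. By Lemma \ref{LemmaStep}, the rings $A_j$ and $A_{j+1}$ are equal, or one is the quadratic transform of the other along $W$. In either case one residue field is finite over the other. This completes the induction.

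Let $\mathcal T$ be the set of two dimensional regular local rings from which $A_0$ is reached by zero or more quadratic transforms along $W$. Its members are contained in $A_0$. Since $\frac zg\in A_t$ and $\frac zg\notin A_0$, there is an index $j$ with $A_j\in\mathcal T$ and $A_{j+1}\notin\mathcal T$.

The ring $A_j$ is not the quadratic transform of $A_{j+1}$, for then $A_{j+1}$ would lie in $\mathcal T$. So $A_{j+1}$ is the quadratic transform of $A_j$ along $W$. As this transform is unique and is not in $\mathcal T$, we must have $A_j=A_0$. Moreover $T_{j+1}$ is a monoidal transform of $T_j$, because $A_{j+1}\not\subset A_j$. By Lemma \ref{LemmaStep}, $C_j$ is regular. It is thus a discrete valuation ring of $L$ dominated by $O$, so $C_j=O$. This contradicts (\ref{eqNot}).
\end{proof}

From dimension four on, the strong form can fail where the weak form holds trivially.

\begin{Theorem}\label{TheoremTwo}
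For every field $k$ and every $n\ge4$, there are an $n$-dimensional regular local ring $R_0$ containing $k$, a valuation ring $V$ dominating it, and two monoidal transforms $R_1$, $R_2$ of $R_0$ along $V$ with centers of height two, such that no ring obtained from $R_1$ by a sequence of monoidal transforms along $V$ contains $R_2$.
\end{Theorem}

\begin{proof}
Let $r=n-3$, let $w$ be an indeterminate, and set $z=u_rw$. Let $R_0$ be the localization of the polynomial ring $B_{r-1}[z,w]$ at $(m_{B_{r-1}},z,w)$, and let $R_1=B_r[w]_{(m_{B_r},w)}$. Define
$$
W=(R_1)_{(g)}\circ L_r[w]_{(w)},\qquad V=W\circ O_r.
$$
Then $V$ dominates $R_1$, and $R_1$ is the monoidal transform of $R_0$ along $V$ with center $(z,w)$. The center of $W$ on $R_1$ is $Q=(g,w)$, and $R_1/Q=D_r$.

We have $R_0/(z+g,w)\cong B_{r-1}$, so $(z+g,w)$ is also a regular prime of height two. Let $R_2$ be the monoidal transform of $R_0$ along $V$ with this center. Since $\frac gw\in m_W$, the element $\frac{z+g}{w}=u_r+\frac gw$ lies in $V$, and hence in $R_2$. A ring which contains $R_1$ and $R_2$ therefore contains $\frac gw$, which is not in $(R_1)_Q$. The theorem now follows from Lemma \ref{LemmaCenter} and (\ref{eqBad}).
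\end{proof}

\section{Global factorization and resolution}

In this section $k$ is an algebraically closed field of any characteristic. A resolution of a projective variety $N$ is a birational morphism $Z\rightarrow N$ with $Z$ smooth and projective.

Suppose that $\phi:X\dashrightarrow Y$ is a birational map of smooth projective varieties. A weak factorization of $\phi$ is an expression of $\phi$ as a composite
$$
X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_t=Y,
$$
where the $X_j$ are smooth projective varieties, and each arrow or its inverse is a blowup with smooth irreducible center. We consider two further conditions.
\begin{enumerate}
\item[(a)] For each $j$, one of the induced maps $X_j\dashrightarrow X$, $X_j\dashrightarrow Y$ is a morphism $\pi_j$.
\item[(b)] The $\pi_j$ can be chosen so that the exceptional locus of $\pi_j$ is a simple normal crossings divisor, which has simple normal crossings with every center of the factorization lying in $X_j$.
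\end{enumerate}
Both conditions are part of the weak factorization theorem in characteristic zero (Theorem 0.3.1 of \cite{AKMW}). A strong factorization is a smooth projective variety obtained from both $X$ and $Y$ by sequences of blowups with smooth centers, compatibly with $\phi$. It gives a weak factorization satisfying (a).

\begin{Theorem}\label{TheoremRes}
Suppose that $n\ge1$, and that every birational map of smooth projective varieties of dimension $n+2$ over $k$ has a weak factorization satisfying (a). Then every projective variety $N$ of dimension $n$ over $k$ has a resolution.

Suppose that the factorizations can be chosen to satisfy (b) as well. Then for every proper closed subset $\Delta$ of $N$, there is a resolution on which the preimage of $\Delta$ is a simple normal crossings divisor.
\end{Theorem}

\begin{proof}
After blowing up $\Delta$, we may assume that it is the support of an effective Cartier divisor. For the first assertion we may take $\Delta$ empty.

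We first map $N$ onto a hypersurface which is singular along the image of $\Delta$. A general linear projection of a suitable projective embedding gives a finite separable morphism $\pi:N\rightarrow{\bf P}^n$ of degree $d\ge2$. For large $m$, the sheaf $\pi_*\mathcal O_N\otimes\mathcal O(m)$ is generated by global sections. As there are only finitely many fields between $k({\bf P}^n)$ and $k(N)$, a general section $s$ of $\pi^*\mathcal O(m)$ gives a primitive element of this extension. Let $\delta$ be a nonzero form, of some degree $e$, which vanishes on $\pi(\Delta)$.

Let $M$ be the ${\bf P}^1$-bundle over ${\bf P}^n$ which compactifies the total space of $\mathcal O(m+e)$. The section $\delta s$ defines a morphism $\rho:N\rightarrow M$, which is finite and birational onto a prime divisor $H$. In a local fiber coordinate $v$, the equation of $H$ is the minimal polynomial of $\delta s$,
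$$
v^d+\delta a_1v^{d-1}+\cdots+\delta^da_d,
$$
where the $a_i$ are regular because $s$ is integral over the normal base. This polynomial lies in $(v,\delta)^2$. Hence $\rho(\Delta)$ is contained in the singular locus of $H$. Since $N$ and $H$ have the same normalization, every resolution of $H$ factors through $N$.

Let $X=M\times{\bf P}^1$, with fiber coordinate $z$. Let $Y\rightarrow M$ be the ${\bf P}^1$-bundle with local fiber coordinates $\frac zf$, where $f$ is a local equation of $H$. These are birational smooth projective varieties of dimension $n+2$. Let $\nu$ be the valuation of the prime divisor $H\times{\bf P}^1$ of $X$. The center of $\nu$ on $Y$ is the subvariety
$$
H_Y=\{f={\textstyle\frac fz}=0\},
$$
which maps isomorphically onto $H$. The local ring $A$ of $Y$ at the generic point of $H_Y$ has regular parameters $f,\frac fz$. Their ratio is $z$, so $\nu$ is the order valuation of $A$.

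Choose a weak factorization of $X\dashrightarrow Y$ satisfying (a). Let $j$ be the least index such that the center $Z$ of $\nu$ on $X_j$ is not a divisor. Then $j\ge 1$, and $X_{j-1}\rightarrow X_j$ is a blowup whose exceptional divisor is the center of $\nu$. Thus $Z$ is the center of this blowup, and is smooth. The map $X_j\dashrightarrow X$ is not a morphism, since otherwise $\nu$ would be a divisor on $X_j$. So $\pi_j$ maps $X_j$ to $Y$, and maps $Z$ onto $H_Y$.

It follows that $\dim Z=n$. The local ring $A'$ of $X_j$ at the generic point of $Z$ is a two dimensional regular local ring which birationally dominates $A$, and is dominated by $\nu$. If $A'\ne A$, then $A'$ dominates a quadratic transform of $A$, by the theorem of Zariski and Abhyankar \cite{Ab1}. But the quadratic transform of $A$ along $\nu$ is the valuation ring of $\nu$, which is impossible since $\dim A'=2$. Hence $A'=A$. Therefore $Z\rightarrow H_Y\cong H$ is a resolution, and it gives a resolution of $N$.

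Now suppose that (b) holds, and let $G$ be the exceptional divisor of $\pi_j$. Since $A'=A$, the center $Z$ is not contained in $G$. Hence $G\cap Z$ is a simple normal crossings divisor on $Z$. The morphism $\pi_j$ is an open immersion on $X_j\setminus G$, so it identifies the smooth variety $Z\setminus G$ with an open subset of $H_Y$. The preimage in $Z$ of the singular locus of $H$ is thus contained in $G\cap Z$, and so is the preimage of $\Delta$. The latter is the support of a Cartier divisor, so it is a union of components of $G\cap Z$.
\end{proof}

\begin{Remark}
If we assume only that weak factorizations exist, without (a), then the exceptional divisor of $X_{j-1}\rightarrow X_j$ is still smooth, projective and birational to $H\times{\bf P}^1$. So in this case $N\times{\bf P}^1$ has a smooth projective model for every $N$ of dimension $n$.
\end{Remark}

\begin{Corollary}\label{CorStrong}
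Suppose that strong factorization holds over $k$ in dimensions $n$ and $n+2$. Then every projective variety of dimension $n$ has a resolution, and every nonzero ideal sheaf $I$ on a smooth projective variety $X$ of dimension $n$ becomes invertible after a sequence of blowups with smooth centers.
\end{Corollary}

\begin{proof}
The first statement follows from Theorem \ref{TheoremRes}. For the second, let $Y$ be a resolution of the blowup of $I$, and take a strong factorization of $X\dashrightarrow Y$.
\end{proof}

We finish with a converse for the maps used in Theorem \ref{TheoremRes}. We say that principalization holds in dimension $m$ if every nonzero ideal sheaf on a smooth projective variety of dimension $m$ becomes the ideal of a divisor with simple normal crossings support, after a sequence of blowups with smooth centers. This is known in characteristic zero \cite{H}, and in all characteristics when $m\le3$ (Theorems 1.2 and 1.3 of \cite{C4}).

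\begin{Theorem}\label{TheoremBundle}
Suppose that $M$ and $M'$ are smooth projective varieties of dimension $m$, with vector bundles $\mathcal E$ and $\mathcal E'$ of rank two. Let $\phi:{\bf P}(\mathcal E)\dashrightarrow{\bf P}(\mathcal E')$ be a birational map which covers a birational map $\psi:M\dashrightarrow M'$. If $\psi$ has a strong factorization, and principalization holds in dimension $m$, then $\phi$ has a strong factorization.
\end{Theorem}

\begin{proof}
A blowup of the base with smooth center induces a blowup of a ${\bf P}^1$-bundle with smooth center. We may therefore assume that $M=M'$, and we are free to blow up $M$ further.

The map $\phi$ is linear on the generic fiber. After twisting $\mathcal E'$ by a line bundle, $\phi^{-1}$ is induced by an injection $\alpha:\mathcal E'\rightarrow\mathcal E$. We principalize the product of the ideal of entries of $\alpha$ and the ideal of its determinant. The first ideal is then invertible, so after another twist $\alpha$ vanishes nowhere. The divisor of $\det\alpha$ is now a sum $H_1+\cdots+H_s$ of smooth prime divisors, with repetitions allowed.

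Locally on $M$, there are a basis $e_1,e_2$ of $\mathcal E$ and equations $f_j$ of the $H_j$ such that $\mathcal E'$ has basis $e_1,f_1\cdots f_se_2$. For $0\le j\le s$, set
$$
\mathcal E_j=\mathcal E'+\mathcal O(-H_1-\cdots-H_j)\mathcal E.
$$
This is a vector bundle with local basis $e_1,f_1\cdots f_je_2$, and $\mathcal E_0=\mathcal E$, $\mathcal E_s=\mathcal E'$. The bundles of lines ${\bf P}(\mathcal E_j)$ have local fiber coordinates $z_j$ which satisfy
\begin{equation}\label{eqChain}
z_{j-1}=f_jz_j.
\end{equation}

Let $Z_j$ be the closure of the common generic fiber in ${\bf P}(\mathcal E_0)\times_M\cdots\times_M{\bf P}(\mathcal E_j)$. We show by induction that $Z_j$ is obtained from $Z_0={\bf P}(\mathcal E)$ by blowups with smooth centers, and that locally over $M$ it is covered by $\mathrm{Spec}(\mathcal O_M[z_j])$ and an open set on which $\frac1{z_j}$ is regular. This is clear for $j=0$.

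The variety $Z_{j+1}$ is the closure of the graph of $Z_j\dashrightarrow{\bf P}(\mathcal E_{j+1})$. Where $\frac1{z_j}$ is regular, so is $\frac1{z_{j+1}}=\frac{f_{j+1}}{z_j}$, and the map is a morphism. On $\mathrm{Spec}(\mathcal O_M[z_j])$, the base ideal of the map is $(z_j,f_{j+1})$, which defines a smooth subscheme. Thus $Z_{j+1}\rightarrow Z_j$ is a blowup with smooth center. One chart of this blowup is $\mathrm{Spec}(\mathcal O_M[z_{j+1}])$, and $\frac1{z_{j+1}}$ is regular on the other. This completes the induction.

The coordinates $\frac1{z_s},\ldots,\frac1{z_0}$ satisfy relations of the form (\ref{eqChain}), with the $f_j$ in the reverse order. The same argument therefore shows that $Z_s$ is obtained from ${\bf P}(\mathcal E_s)={\bf P}(\mathcal E')$ by blowups with smooth centers.
\end{proof}

A birational map of $({\bf P}^1)^n$ to itself is triangular if its $i$-th coordinate is an invertible fractional linear function of $z_i$ with coefficients in $k(z_1,\ldots,z_{i-1})$, for every $i$.

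\begin{Corollary}
The following birational maps have strong factorizations.
\begin{enumerate}
\item Triangular maps of $({\bf P}^1)^n$, for all $n$ in characteristic zero, and for $n\le4$ in positive characteristic.
\item In characteristic zero, birational maps ${\bf P}(\mathcal E)\dashrightarrow{\bf P}(\mathcal E')$ of ${\bf P}^1$-bundles which cover a birational map of smooth projective threefolds.
\end{enumerate}
\end{Corollary}

\begin{proof}
The first statement follows from Theorem \ref{TheoremBundle} by induction on $n$. For the second, birational maps of smooth projective threefolds in characteristic zero have strong factorizations, by Theorem 3 of \cite{TZ}, so Theorem \ref{TheoremBundle} applies.
\end{proof}

\end{document}
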